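\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\demph}[1]{\textbf{#1}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\LL}{\mathbf{L}'}
\newcommand{\Mult}{\mathbf{Mult}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\Cw}{\mathbf{Cat}_{(\infty,\infty)}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Comparing contractible multicategories with $\Theta$-spaces}
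\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Leinster's Definition $\LL$, a weak $\omega$-category is a globular multicategory whose domain map is contractible and bijective on $0$-cells. We prove that this definition agrees with the standard one in every dimension. We first associate a complete Segal $\Theta$-space to each such multicategory, and show that every cell of the $\Theta$-space is represented by a cell of the multicategory. We then show that inverting the equivalences between these multicategories gives the $\infty$-category of all $(\infty,\infty)$-categories. The comparison restricts to $(\infty,n)$-categories and to weak $n$-categories for every finite $n$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Leinster's survey \cite{survey} sets out ten definitions of weak $n$-category and leaves open whether they describe the same objects. For the main models based on Segal conditions the comparison problem has since been solved \cite{bsp,br}, and their common homotopy theory is now the standard against which other definitions are tested. Here we carry out this test for the definition that the survey calls $\LL$; see also \cite[Section 10.2]{book}.

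In Definition $\LL$ composition is not an operation. Besides a globular set of cells there is a globular set of \emph{reasons}. A reason
\[ r\colon \big(a \xrightarrow{\ f\ } b \xrightarrow{\ g\ } c\big) \ \Longrightarrow\ \big(a \xrightarrow{\ h\ } c\big) \]
records that $h$ is a composite of $f$ and $g$, and there are similar reasons for pasting diagrams of every shape. Reasons can be substituted into one another, and so form a multicategory. The main axiom says that a pasting diagram has a composite, however we have chosen to compose its source and its target. This one axiom is meant to supply the composites, the associators and all the higher coherence cells.

We show that it does. Write $\LL$ for the category of these multicategories, $\LL_n$ for the $n$-dimensional ones, and $\LL_{(\infty,n)}$ for those whose cells are invertible above dimension $n$. The survey does not define equivalences, so we define a class $W$ of them, using only cells and reasons. Our main result (Theorem~\ref{main}) gives equivalences of $\infty$-categories
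\[
\begin{array}{rcl}
\LL[W^{-1}] &\simeq& \Cw,\\[2pt]
\LL_{(\infty,n)}[W^{-1}] &\simeq& \Cat_{(\infty,n)},\\[2pt]
\LL_n[W^{-1}] &\simeq& \Cat_{(n,n)},
\end{array}
\]
where the right-hand sides are defined by Rezk's $\Theta$-spaces \cite{rezk}.

Leinster examined the cases $n\leq 2$ in \cite{survey}; in dimension $2$ the definition is close to Makkai's anabicategories \cite{makkai}. We know of no earlier comparison of $\LL$ with a Segal-type model for $n\geq 3$. The closest work concerns the algebraic globular definitions, such as that of Batanin \cite{batanin}. Berger constructed cellular nerves for algebras over globular operads \cite{berger1}, and Cottrell studied multisimplicial nerves, proving the Segal condition in dimension $2$ \cite{cottrell}. For Grothendieck's $\infty$-groupoids, Henry reduced the homotopy hypothesis to a conjecture on pushouts \cite{henry}, a proof of which is given in the recent preprint \cite{openai}. That result concerns structures in which all cells are invertible, and we do not use it.

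The comparison functor is easy to write down. A multicategory $C$ gives a category whose objects are pasting diagrams and whose morphisms are built from reasons, and we let $NC$ be the colimit of all these pasting diagrams in $\Cw$. The difficulty is that such a colimit creates coherence cells freely, and it is not clear that $C$ already contains them. We prove that it does by examining one dimension at a time. If we remember the cells and reasons of $C$ only below dimension $k$, we can form a family of $(\infty,\infty)$-categories $X^k_e$, one for each parallel pair $e$ of $(k-1)$-cells. We show that
\begin{itemize}
\item every object of $X^k_e$ is equivalent to a $k$-cell of $C$, and
\item the hom from $u$ to $v$ in $X^k_e$ is $X^{k+1}_{(u,v)}$.
\end{itemize}
Thus each level is enriched in the next, and the bottom level is $NC$. The technique of relating contractible globular structure to iterated enrichment occurs, for operads, in \cite{cheng,bcw}. In our setting the enrichment is homotopy coherent, and contractibility enters as the statement that strings of arrows can be lifted along a certain functor.

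In Section~\ref{defs} we recall the two theories and define equivalences. In Section~\ref{real} we construct $N$ and prove the statement just described. In Section~\ref{adjoin} we compute the effect on $NC$ of adjoining cells to $C$, and use this to lift diagrams of $(\infty,\infty)$-categories to diagrams of multicategories. In Section~\ref{comp} we identify the maps that $N$ inverts and deduce the main theorem.

\subsection*{Remarks on invertibility}

In infinite dimensions a cell may be called invertible either inductively or coinductively, and the two choices give different theories. We use the inductive notion, so $\Cw$ is the limit of the $\Cat_{(\infty,n)}$ along the functors that discard non-invertible cells. No marking of cells is needed to detect this notion in a multicategory, because the reasons already tell us which cells are coherence cells. The coinductively complete $(\infty,\infty)$-categories form a reflective localisation of $\Cw$ \cite{orw}. By our theorem they too are a localisation of $\LL$, at a larger class of maps.

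\subsection*{Conventions}

An $\infty$-category is an $(\infty,1)$-category, and localisations of large categories are formed in a larger universe. Presheaves take values in spaces. A functor $f$ induces adjoint functors $f_!\dashv f^*\dashv f_*$ on presheaves. We often use the fact that the limit of a presheaf can be computed on a full subcategory in either of two cases: when the subcategory is reflective, and when the presheaf is right Kan extended from it.

\section{The two definitions}\label{defs}

In this section we fix notation for pasting diagrams and then give the two definitions to be compared.

\subsection{Pasting schemes}

Let $T$ be the free strict $\omega$-category monad on globular sets. It is cartesian and preserves coproducts \cite[Appendix F]{book}. Two $k$-cells are \demph{parallel} if $k=0$ or if they have the same source and the same target. A \demph{$k$-frame} is a parallel pair of $(k-1)$-cells; by convention there is exactly one $0$-frame. Every $k$-cell has a $k$-frame, formed by its source and target.

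A \demph{pasting scheme} $\theta$ is the globular set associated to a finite planar rooted tree. We write $D_k$ for the $k$-disc and $\ob\theta$ for the set of $0$-cells of $\theta$. A $k$-cell of $TA$, or \demph{$k$-pasting diagram} in $A$, is a scheme $\theta$ of dimension at most $k$ together with a map $\theta\to A$.

The schemes are the objects of Joyal's category $\Theta$, in which a morphism $\theta'\to\theta$ is a map of globular sets $\theta'\to T\theta$. It is \demph{inert} if it comes from a map of globular sets $\theta'\to\theta$, and \demph{active} if it factors through no proper inert map into $\theta$. We need the following facts \cite{berger1,berger2}; see also \cite[Section 2]{haugseng}.

\begin{enumerate}
\item[($\Theta$1)] Inert maps are monic, and every morphism is uniquely an active map followed by an inert one. We write $\Sub(\theta)$ for the poset of inert maps into $\theta$.

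\item[($\Theta$2)] Fix $k\geq0$, and for a scheme $c$ of dimension at most $k$ let $\gamma c$ be its set of $k$-cells. Cutting a tree at height $k$ expresses each scheme uniquely as $c(\tau_s)_{s\in\gamma c}$, where the $\tau_s$ are schemes. Its cells of dimension less than $k$ are those of $c$, and its $k$-cells are the pairs $(s,v)$ with $v\in\ob\tau_s$.

A morphism $c'(\tau'_{s'})\to c(\tau_s)$ consists of a morphism $f\colon c'\to c$ and a morphism $g_s\colon\tau'_{s'}\to\tau_s$ whenever $s$ occurs in $f(s')$. It acts as $f$ below dimension $k$, and sends $(s',v)$ to the diagram $f(s')$ with each $s$ replaced by $(s,g_sv)$.

\item[($\Theta$3)] If $f\colon c'\to c$ is active and $\dim c'\leq k$, then $\dim c\leq k$ and each $s\in\gamma c$ occurs in exactly one $f(s')$ with $s'\in\gamma c'$.
\end{enumerate}
We write $\Sigma^k\tau$ for $D_k(\tau)$. For $k=1$ the expression in ($\Theta$2) is written $[m](\tau_1,\dots,\tau_m)$.

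\subsection{Leinster's definition}

\begin{definition}
A \demph{globular multicategory} $C$ is a $T$-multicategory. That is, it is a span of globular sets
\[ TC_0 \xleftarrow{\ \dom\ } C_1 \xrightarrow{\ \cod\ } C_0 \]
with an associative and unital composition $C_1\times_{TC_0}TC_1\to C_1$. The cells of $C_0$ are the \demph{cells} of $C$, and those of $C_1$ are its \demph{reasons}. We write $\Mult$ for the category of globular multicategories whose only $0$-reasons are identities, with the maps that preserve all the structure.
\end{definition}

So each cell $u$ has an identity reason $1_u$. If $r$ is a reason and $\rho$ is a pasting diagram of reasons whose codomains form $\dom r$, there is a composite $r\circ\rho$. It has the same codomain as $r$, and its domain is obtained by pasting the domains in $\rho$.

\begin{definition}
For $k\geq1$, a \demph{$k$-problem} is a triple $(\pi,r^-,r^+)$, where $\pi$ is a $k$-pasting diagram of cells, and $r^-,r^+$ are parallel $(k-1)$-reasons whose domains are the source and target of $\pi$. Its frame is $(\cod r^-,\cod r^+)$. A \demph{solution} is a $k$-reason with domain $\pi$, source $r^-$ and target $r^+$.

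We write $\LL\subset\Mult$ for the full subcategory of those $C$ in which every problem has a solution.
\end{definition}

This says exactly that $\dom$ is bijective on $0$-cells and contractible, so the objects of $\LL$ are Leinster's weak $\omega$-categories.

\begin{definition}\label{ndim}
An object $C$ of $\LL$ lies in the full subcategory $\LL_n$ if
\begin{itemize}
\item for $k\geq n$, the source and target maps from $(k+1)$-cells to $k$-cells are equal and bijective, and
\item problems of dimension at least $n$ have unique solutions.
\end{itemize}
\end{definition}

Equivalently, we can work with $n$-globular sets throughout, and ask that problems have solutions which are unique in dimension $n$. Such a structure extends uniquely, up to isomorphism, to an object of $\LL_n$: above dimension $n$ the cells are formal identities and the reasons are the problems themselves.

\begin{examples}\mbox{}
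\begin{enumerate}
\item A strict $\omega$-category $A$ gives an object of $\LL$ with $C_0=A$ and $C_1=TA$.
\item Let $P$ be a contractible globular operad with only one operation of dimension $0$. A $P$-algebra $A$ gives an object of $\LL$ with $C_0=A$, in which a reason is an operation of $P$ together with inputs from $A$.
\end{enumerate}
\end{examples}

We now define equivalences. Let $C\in\LL$, and let $u\colon a\to b$ and $v\colon b\to c$ be $k$-cells. A \demph{composite} of $u$ and $v$ is the codomain of any solution of $((u,v),1_a,1_c)$. An \demph{identity} on $a$ is the codomain of any solution of $(\pi,1_a,1_a)$, where $\pi$ is the degenerate $k$-pasting diagram on $a$.

\begin{definition}\label{inv}
The \demph{invertible} cells of $C$ form the smallest class $I$ of cells of positive dimension with the following properties.
\begin{enumerate}
\item If $k\geq1$ and all the $k$-cells occurring in the domain of a $k$-reason lie in $I$, then so does its codomain.
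\item A cell $u\colon a\to b$ lies in $I$ if there is a cell $v\colon b\to a$ such that $I$ contains a cell from a composite of $u$ and $v$ to an identity on $a$, and a cell from a composite of $v$ and $u$ to an identity on $b$.
\end{enumerate}
\end{definition}

Note that (1) applies in particular when the domain contains no $k$-cells. Thus identities, associators and the other coherence cells are invertible.

\begin{definition}\label{equiv}
A map $f\colon C\to C'$ in $\LL$ is an \demph{equivalence} if
\begin{enumerate}
\item for each frame $e$ of $C$ and each cell $u'$ with frame $fe$, there is a cell $u$ with frame $e$ and an invertible cell $fu\to u'$, and
\item a cell $u$ is invertible whenever $fu$ is.
\end{enumerate}
We write $W$ for the class of equivalences.
\end{definition}

\subsection{$\Theta$-spaces}

A presheaf $X$ on $\Theta$ is \demph{Segal} if each $X(\theta)$ is the limit of the values of $X$ on the discs in $\theta$. For $a,b\in X(D_0)$, the presheaf $\hom_X(a,b)$ sends $\tau$ to the fibre of $X(\Sigma\tau)\to X(D_0)^2$ over $(a,b)$. By \cite[Section 2]{haugseng}, $X$ is Segal precisely when its homs are Segal and
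\[ X([m](\tau_1,\dots,\tau_m))\simeq X(\Sigma\tau_1)\times_{X(D_0)}\dots\times_{X(D_0)}X(\Sigma\tau_m). \]
A \demph{$k$-frame} in $X$ is a map $e\colon\partial D_k\to X$, where $\partial D_k$ is the colimit of the proper subdiscs of $D_k$. We write $X[e]$ for the space of $k$-cells with frame $e$. A Segal presheaf is \demph{complete} if, for all $e$ and all $u,v\in X[e]$, the space of paths from $u$ to $v$ maps by an equivalence to the subspace of invertible cells in $X[u,v]$.

We write $\Cw$ for the $\infty$-category of complete Segal presheaves. It contains $\Theta$, is closed under homs and filtered colimits, and is an accessible localisation of the presheaves on $\Theta$. We call the reflector $L$. The full subcategory $\Cat_{(\infty,n)}$ consists of the objects whose cells above dimension $n$ are invertible. Such an object lies in $\Cat_{(n,n)}$ if moreover $X[e]$ is discrete for each $n$-frame $e$. These are Rezk's $(\infty,n)$-categories and weak $n$-categories \cite{rezk}.

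Call a Segal presheaf \demph{locally complete} if its homs lie in $\Cw$. Call a map a \demph{covering} if it is surjective on components of objects and an equivalence on all homs.

\begin{lemma}\label{dk}
Let $V$ be locally complete and $X\in\Cw$. A map $V\to X$ induces an equivalence $LV\to X$ if and only if it is a covering. In particular $L$ inverts coverings between locally complete presheaves.
\end{lemma}

\begin{proof}
For presheaves on the category $\Theta_d$ of schemes of dimension at most $d$, where $d\geq1$, this is the known description of completion by Dwyer--Kan equivalences; see \cite[Theorem 8.18]{br}, \cite[Section 6]{bergner} or \cite{tuominen}. Let $L_dV$ be the completion of the restriction of $V$ to $\Theta_d$. By the finite case, $L_{d+1}V$ restricts to $L_dV$. These presheaves therefore assemble to an object of $\Cw$, which has the universal property of $LV$ because $\Theta$ is the union of the $\Theta_d$. The claim now follows by restricting to each $\Theta_d$.
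\end{proof}

A map $g\colon X\to Y$ in $\Cw$ is \demph{surjective} if $X[e]\to Y[ge]$ is surjective on components for every frame $e$.

\begin{lemma}\label{whitehead}
A surjective map $g\colon X\to Y$ is an equivalence if any one of the following holds.
\begin{enumerate}
\item It reflects invertibility of cells.
\item The map $X[e]\to Y[ge]$ is injective on components for all $k$-frames $e$ with $k\geq1$.
\item $X$ lies in $\Cat_{(\infty,n)}$ for some $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (1). By completeness, the map induced by $X[e]\to Y[ge]$ on paths from $u$ to $v$ is a pullback of $X[u,v]\to Y[gu,gv]$. So if all the maps $X[e]\to Y[ge]$ are $m$-connected, they are all $(m+1)$-connected. Hence they are equivalences. By induction on $k$ so is $X(D_k)\to Y(D_k)$, and the Segal condition finishes the argument.

For the other cases, suppose that $gu$ is invertible, and choose $v$ such that $gv$ is an inverse. Under (2), both composites of $u$ and $v$ lie in the components of the identities, so $u$ is invertible. Under (3), lift the invertible cells from the two composites of $gu$ and $gv$ to the identities. The lifts are invertible by downward induction on dimension, so again $u$ is invertible.
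\end{proof}

\section{Realisation}\label{real}

In this section we construct the comparison functor $N$, and show that for $C\in\LL$ every cell of $NC$ comes from a cell of $C$.

\subsection{The category of pasting diagrams}

The following construction is the many-object form of the globular theory of an operad \cite{berger1}.

\begin{definition}
Let $C\in\Mult$. An object of the category $\cl{A}_C$ is a scheme $\theta$ with a labelling $x\colon\theta\to C_0$. A morphism $(\theta',x')\to(\theta,x)$ is a pair of globular maps $f\colon\theta'\to T\theta$ and $\rho\colon\theta'\to C_1$ with
\[ \cod\circ\rho=x',\qquad \dom\circ\rho=Tx\circ f. \]
Morphisms are composed using the compositions of $\Theta$ and $C$. We write $F\colon\cl{A}_C\to\Theta$ for the forgetful functor. The \demph{realisation} of $C$ is the colimit in $\Cw$
\[ NC=\colim_{(\theta,x)\in\cl{A}_C}\theta\ =\ LF_!1. \]
\end{definition}

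Since schemes are connected and finite, $C\mapsto\cl{A}_C$ preserves coproducts and filtered colimits, and hence so does $N$. A $k$-cell $u$ of $C$ gives an object $(D_k,u)$, and so a $k$-cell $\bar u$ of $NC$. Likewise a frame $e$ gives a frame $\bar e$, and if $u$ has frame $e$ then $\bar u\in NC[\bar e]$.

Call $(f,\rho)$ \demph{active} if $f$ is active, and \demph{inert} if $f$ is inert and $\rho$ consists of identities. By ($\Theta$1), every morphism is uniquely an active morphism followed by an inert one. This factorisation makes $\Sub(\theta)$ a reflective subcategory of the slice over $(\theta,x)$.

\subsection{Forgetting the higher labels}

For the rest of this section fix $C\in\LL$ and write $\cl{A}=\cl{A}_C$. Define $\cl{A}_k$ in the same way as $\cl{A}$, but with $x$ and $\rho$ given only on cells of dimension less than $k$. We obtain forgetful functors $F_k\colon\cl{A}\to\cl{A}_k$ and a tower
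\[ \cdots\lra\cl{A}_2\xrightarrow{\ p\ }\cl{A}_1\xrightarrow{\ p\ }\cl{A}_0=\Theta. \]
Each $\cl{A}_k$ has an active--inert factorisation as before.

Fix $k$. An object $a$ of $\cl{A}_k$ or $\cl{A}_{k+1}$ of shape $c(\tau_s)$ receives an inert map $a_s\to a$ for each $s\in\gamma c$, where $a_s$ has shape $\Sigma^k\tau_s$. A presheaf $X$ on either category is \demph{$k$-multiplicative} if all the maps
\[ X(a)\lra\prod_{s\in\gamma c}X(a_s) \]
are equivalences. An object of $\cl{A}_k$ of shape $\Sigma^k\tau$ is labelled just by a $k$-frame $e$. So a presheaf $X$ on $\cl{A}_k$ gives presheaves on $\Theta$ defined by $X_e(\tau)=X(\Sigma^k\tau,e)$.

\begin{definition}
Let $\cl{X}_k$ be the $\infty$-category of $k$-multiplicative presheaves $X$ on $\cl{A}_k$ such that $X_e\in\Cw$ for every $k$-frame $e$.
\end{definition}

These are the presheaves local for a certain set of maps, so $\cl{X}_k$ is reflective. We have $\cl{X}_0=\Cw$. An object of $\cl{X}_{k+1}$ is also $k$-multiplicative, since each node of height $k+1$ lies above a unique node of height $k$.

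It will be convenient to consider only those schemes $c(\tau_s)$ in which all the $\tau_s$ agree. Let $\cl{O}\subset\cl{A}_k$ and $\cl{P}\subset\cl{A}_{k+1}$ be the full subcategories of objects of dimension at most $k$. We use the same letter for an object of $\cl{O}$ and its shape. The functor $p\colon\cl{P}\to\cl{O}$ forgets the labels and reasons on $k$-cells.

\begin{lemma}\label{lift}
Given $f\colon c'\to c$ in $\cl{O}$ and an object $x$ of $\cl{P}$ over $c$, there is a morphism $x'\to x$ over $f$.
\end{lemma}

\begin{proof}
If $k=0$ then $f$ is an identity. Otherwise each $s'\in\gamma c'$ gives a $k$-problem, formed by the diagram $f(s')$ labelled by $x$ and the reasons that $f$ assigns to the source and target of $s'$. Choose a solution, and label $s'$ by its codomain.
\end{proof}

Define a category $\cl{Q}$ as follows.
\begin{itemize}
\item An object is a triple $(c,\tau,x)$ with $c\in\cl{O}$, $\tau\in\Theta$, and $x=(x_v)_{v\in\ob\tau}$ a family of objects of $\cl{P}$ over $c$.
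\item A morphism $(c',\tau',x')\to(c,\tau,x)$ consists of $f\colon c'\to c$, $g\colon\tau'\to\tau$, and morphisms $x'_v\to x_{gv}$ over $f$.
\end{itemize}
By ($\Theta$2) we have a commutative square
\[ \xymatrix{ \cl{Q}\ar[r]^-{\varepsilon}\ar[d]_q & \cl{A}_{k+1}\ar[d]^p\\ \cl{O}\times\Theta\ar[r]_-{\delta} & \cl{A}_k } \]
in which $\delta(c,\tau)$ has shape $c(\tau,\dots,\tau)$, and $\varepsilon$ gives the $k$-cell $(s,v)$ the label $x_v(s)$. Restricting to the $k$-cells of $c$ defines maps $a_s\to a$ in the left-hand categories too, so $k$-multiplicativity makes sense there.

The next lemma is analogous to \cite[Theorem 2.4.3.18]{lurie} and to the comparison in \cite{haugseng}.

\begin{lemma}\label{diag}
The functors $\varepsilon^*$ and $\delta^*$ restrict to equivalences on $k$-multiplicative presheaves.
\end{lemma}

\begin{proof}
We treat $\varepsilon$; for $\delta$, omit the labels and reasons of dimension $k$. Let $Z$ be $k$-multiplicative on $\cl{Q}$, and let $a\in\cl{A}_{k+1}$ have shape $c(\tau_s)$. Then $\varepsilon_*Z(a)$ is the limit of $Z$ over the comma category $\varepsilon\downarrow a$.

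Let $\cl{J}$ be the full subcategory of $\varepsilon\downarrow a$ on those objects for which the map to $c$ is inert and all the reasons are identities. An object of $\cl{J}$ amounts to a triple $(c'',\tau,g)$, where $c''\in\Sub(c)$ and $g=(g_s\colon\tau\to\tau_s)_{s\in\gamma c''}$.

We claim that $\cl{J}$ is reflective. An object $\omega$ of $\varepsilon\downarrow a$ involves a map $f\colon c'\to c$, maps $g_s\colon\tau\to\tau_s$, and some reasons. Let $c''$ be the middle object of the active--inert factorisation of $f$. By ($\Theta$3) the $g_s$ are indexed exactly by $\gamma c''$, so we obtain a map $\omega\to(c'',\tau,g)$. A map from $\omega$ to an object $(d,\tau',h)$ of $\cl{J}$ can exist only if $c''\subset d$. In that case it amounts to a map $w\colon\tau\to\tau'$ with $h_sw=g_s$ for $s\in\gamma c''$, since its reasons must be those of $\omega$. Maps from $(c'',\tau,g)$ have the same description, which proves the claim.

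Now let $\cl{J}_0\subset\cl{J}$ be the full subcategory where $c''$ is a $k$-disc. Then
\[ \cl{J}_0=\coprod_{s\in\gamma c}\Theta/\tau_s, \qquad \cl{J}_0\downarrow(c'',\tau,g)=\coprod_{s\in\gamma c''}\Theta/\tau. \]
By the second formula and multiplicativity, the presheaf $Z$ on $\cl{J}$ is right Kan extended from $\cl{J}_0$. By the first, the projections give an equivalence
\[ \varepsilon_*Z(a)\simeq\prod_{s\in\gamma c}Z(a_s), \]
where $a_s$ is regarded as an object of $\cl{Q}$ over $D_k$.

Hence $\varepsilon_*Z$ is $k$-multiplicative. The counit $\varepsilon^*\varepsilon_*Z\to Z$ is an equivalence at objects over $D_k$, and therefore everywhere. Finally, $\varepsilon^*$ is conservative on $k$-multiplicative presheaves because each $a_s$ lies in the image of $\varepsilon$.
\end{proof}

\subsection{The enrichment step}

We now pass from $\cl{X}_{k+1}$ to $\cl{X}_k$. If $X'\in\cl{X}_{k+1}$ and $u$ is a $k$-cell with frame $e$, then $X'(D_k,u)$ is an empty product, so is contractible. A map $\eta\colon X'\to p^*X$ therefore determines an object $\eta u$ of $X_e$.

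\begin{proposition}\label{step}
For each $X'\in\cl{X}_{k+1}$ there is an $X\in\cl{X}_k$ and a map $\eta\colon X'\to p^*X$ with the following properties.
\begin{enumerate}
\item For all $X''\in\cl{X}_k$ the induced map $\Map(X,X'')\to\Map(X',p^*X'')$ is an equivalence.
\item Every object of $X_e$ is equivalent to $\eta u$ for some $k$-cell $u$ with frame $e$.
\item For $k$-cells $u,v$ with frame $e$, the map $X'_{(u,v)}\to\hom_{X_e}(\eta u,\eta v)$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $Z=\varepsilon^*X'$. Regard $q_!Z$ as a functor from $\cl{O}^{\mathrm{op}}$ to presheaves on $\Theta$, and apply $L$ pointwise to obtain $Y=Lq_!Z$. The main task is to compute $Y$.

Let $\Delta/\cl{O}$ be the category of simplices $\sigma\colon[j]\to\cl{O}$, and let $\ell\colon\Delta/\cl{O}\to\cl{O}$ send $\sigma$ to $\sigma(j)$. For any category, this last vertex functor is the localisation at the inclusions $[0]\to[j]$ of last vertices; the result is due to Joyal, and a proof is in \cite{stevenson}. In particular $\ell^*$ is fully faithful.

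Write $\Lift(\sigma)$ for the set of lifts of $\sigma$ to $\cl{P}$. Let
\[ \tilde q\colon\widetilde{\cl{Q}}\lra(\Delta/\cl{O})\times\Theta \]
be the discrete fibration whose fibre over $(\sigma,\tau)$ is $\Lift(\sigma)^{\ob\tau}$. Taking last vertices gives a functor $\tilde\ell\colon\widetilde{\cl{Q}}\to\cl{Q}$ with $q\tilde\ell=(\ell\times1)\tilde q$.

Both $\cl{Q}$ and $\widetilde{\cl{Q}}$ are cartesian fibrations over $\Theta$, by reindexing of families, and $\tilde\ell$ preserves cartesian arrows. Hence $\tilde\ell_!$ is computed fibre by fibre. Over $\tau$, the functor $\tilde\ell$ is the last vertex functor of the fibre $\cl{Q}_\tau$. So the counit $\tilde\ell_!\tilde\ell^*Z\to Z$ is an equivalence, and
\[ q_!Z\simeq(\ell\times1)_!V,\qquad\text{where } V=\tilde q_!\tilde\ell^*Z. \]
Explicitly, for $\tau=[m](\tau_1,\dots,\tau_m)$ we have
\begin{align*}
V(\sigma)(\tau)&=\coprod_{\xi_0,\dots,\xi_m\in\Lift(\sigma)}Z\big(\sigma(j),\tau,(\xi_i(j))_i\big)\\
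&\simeq\coprod_{\xi_0,\dots,\xi_m\in\Lift(\sigma)}\ \prod_{i=1}^m\ \prod_{s\in\gamma\sigma(j)}X'_{(\xi_{i-1}(j)(s),\ \xi_i(j)(s))}(\tau_i),
\end{align*}
since $X'$ is $(k+1)$-multiplicative. Thus $V(\sigma)$ is locally complete, its set of objects is $\Lift(\sigma)$, and its homs depend only on the last vertices of the lifts.

By Lemma~\ref{lift}, every lift of $\sigma(j)$ extends to a lift of $\sigma$. So $V(\sigma)\to V(\sigma(j))$ is a covering, and is inverted by $L$ (Lemma~\ref{dk}). It follows that $LV$ lies in the image of $\ell^*$. Since $L$ is a left adjoint, $Y$ is the left Kan extension of $LV$ along $\ell$, formed in $\Cw$. The unit $LV\to\ell^*Y$ is therefore an equivalence. Evaluating at a $0$-simplex $c$ and using Lemma~\ref{dk} again, we find that
\begin{equation}\label{cover}
V(c)\lra Y(c)\quad\text{is a covering.}
\end{equation}
Here $V(c)(\tau)=\coprod_xZ(c,\tau,x)$, and the map is given on each summand by the unit $Z\to q^*Y$.

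The formula for $V$ shows that $V(c)\to\prod_sV(c_s)$ is an equivalence. This map is compatible with $Y(c)\to\prod_sY(c_s)$, by naturality of the unit. A product of coverings is a covering, so Lemma~\ref{dk} identifies both $Y(c)$ and $\prod_sY(c_s)$ with $LV(c)$. Thus $Y$ is $k$-multiplicative.

By Lemma~\ref{diag} we have $Y\simeq\delta^*X$ for some $X\in\cl{X}_k$, and the unit $Z\to q^*Y$ comes from a map $\eta\colon X'\to p^*X$. For $X''\in\cl{X}_k$ the same lemma gives
\[ \Map(X',p^*X'')\simeq\Map(Z,q^*\delta^*X'')\simeq\Map(Y,\delta^*X'')\simeq\Map(X,X''), \]
where the middle step uses that $\delta^*X''$ takes values in $\Cw$. This is (1). Statements (2) and (3) are \eqref{cover} for $c=(D_k,e)$.
\end{proof}

\subsection{The cells of the realisation}

We now apply the enrichment step at every level of the tower.

\begin{theorem}\label{cells}
Let $C\in\LL$ and let $e$ be a frame of $C$. Every component of $NC[\bar e]$ contains $\bar u$ for some cell $u$ of $C$ with frame $e$.
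\end{theorem}

\begin{proof}
Put $S_k=(F_k)_!1$, and let $X^k$ be its reflection into $\cl{X}_k$. Then $X^0=NC$ and $S_k=p_!S_{k+1}$. We first show that for $X\in\cl{X}_k$ the map
\begin{equation}\label{restrict}
\Map(X^{k+1},p^*X)\lra\Map(S_{k+1},p^*X)\simeq\Map(X^k,X)
\end{equation}
is an equivalence.

Let $i\colon\cl{P}\to\cl{A}_{k+1}$ be the inclusion and put $M=i_*i^*p^*X$. The presheaf $i^*X^{k+1}$ is terminal, by multiplicativity. So is $i^*S_{k+1}$: an object $b$ of $\cl{P}$ may be regarded as an object of $\cl{A}$, and $b\downarrow F_{k+1}=b\downarrow\cl{A}$ has an initial object. Hence
\[ \Map(1,M)\simeq\Map(X^{k+1},M)\simeq\Map(S_{k+1},M). \]
Both sides of \eqref{restrict} map to this space, by the unit $p^*X\to M$. Over a point $\phi\colon1\to M$ the map of fibres is
\[ \Map(X^{k+1},R)\lra\Map(S_{k+1},R),\qquad\text{where } R=p^*X\times_M1. \]
It is therefore enough to show that $R\in\cl{X}_{k+1}$.

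Let $a=(\theta,x)\in\cl{A}_{k+1}$ with $\theta=c(\tau_s)$, and let $e_s$ be the frame that $x$ gives to $s$. By factorisation and ($\Theta$3), $M(a)$ is the limit of $p^*X$ over the elements of $\Sub(\theta)$ of dimension at most $k$. On this poset $p^*X$ is right Kan extended from the discrete set of $k$-cells, by multiplicativity. So the map $p^*X(a)\to M(a)$ is
\[ \prod_sX_{e_s}(\tau_s)\lra\prod_s\prod_{v\in\ob\tau_s}X_{e_s}(D_0). \]
Write $\tau_s=[m_s](\tau_{s,1},\dots,\tau_{s,m_s})$. The Segal condition then gives
\[ R(a)\simeq\prod_s\prod_{j=1}^{m_s}\hom_{X_{e_s}}\big(\phi x(s,j-1),\,\phi x(s,j)\big)(\tau_{s,j}). \]
Thus $R$ is $(k+1)$-multiplicative, and each $R_{(u,v)}$ is a hom of some $X_e$. So $R\in\cl{X}_{k+1}$, and \eqref{restrict} is an equivalence.

Under \eqref{restrict} the identity of $X^k$ corresponds to a map $\eta\colon X^{k+1}\to p^*X^k$, compatible with the canonical points $1\to F_{k+1}^*X^{k+1}$ and $1\to F_k^*X^k$. This map has the universal property (1) of Proposition~\ref{step}, and so it also has properties (2) and (3).

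Let $e$ be a $k$-frame. Applying (3) at the levels $k-1,\dots,0$ identifies $X^k_e$ with the iterated hom of $NC$ at $\bar e$. In particular $X^k_e(D_0)\simeq NC[\bar e]$. By compatibility with the canonical points, this equivalence takes $\eta u$ to $\bar u$. The result now follows from (2).
\end{proof}

\begin{remark}\label{frames}
It follows by induction on dimension that every frame of $NC$ is equivalent to one of the form $\bar e$, and every cell to one of the form $\bar u$.
\end{remark}

\section{Adjoining cells}\label{adjoin}

In this section we work in the opposite direction, building a multicategory with a prescribed realisation. We only ever adjoin reasons whose domains are old and whose codomains are new. Two such reasons cannot be composed with each other, so the extension can be described explicitly.

\subsection{Extensions}

Let $B\in\Mult$. An \demph{attaching datum} in $B$ is a $k$-frame $e$ together with a family $R$ of $k$-problems with frame $e$. If $k=0$ then $R$ is empty.

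\begin{definition}
Given a family of attaching data $(e_i,R_i)$, of dimensions $k_i$, the \demph{extension} $B'$ has the cells of $B$ and a new cell $y_i$ with frame $e_i$ for each $i$. Its reasons are
\begin{itemize}
\item the reasons of $B$,
\item an identity $1_{y_i}$ for each $i$, and
\item formal composites $r\circ\rho$, where $r=(\pi,r^-,r^+)$ is a member of $R_i$, and $\rho$ is a $k_i$-pasting diagram of reasons of $B$ whose codomains form $\pi$.
\end{itemize}
The reason $r\circ\rho$ has codomain $y_i$, and its domain is obtained by pasting the domains in $\rho$. Its source and target are the composites of $r^-$ and $r^+$ with the source and target of $\rho$.
\end{definition}

Every reason other than the $1_{y_i}$ has its domain in $B$, and only reasons of $B$ can be substituted into such a domain. So composition is determined by that of $B$, the unit law, and the rule $(r\circ\rho)\circ\rho'=r\circ(\rho\circ\rho')$. The axioms follow from those of $B$. Taking $\rho$ to consist of identities, we see that each member of $R_i$ has a solution in $B'$.

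Write $D(R)$ for the result of gluing copies of $D_k$, indexed by $R$, along $\partial D_k$. For $R$ of size $0$, $1$ and $2$ this is $\partial D_k$, $D_k$ and $\partial D_{k+1}$ respectively. The \demph{trivial problem} on a cell $w\colon a\to b$ is $(w,1_a,1_b)$.

\begin{lemma}\label{pushout}
There is a pushout in $\Cw$
\[ \xymatrix{ \coprod_iD(R_i)\ar[r]\ar[d] & \coprod_iD_{k_i}\ar[d]^{(\bar y_i)}\\ NB\ar[r] & NB' } \]
natural in $B$ and the attaching data. If $R_i$ is empty, its attaching map is $\bar e_i$. If $R_i$ consists of the trivial problems on $w$ and $w'$, its attaching map is $(\bar w,\bar w')$.
\end{lemma}

\begin{proof}
Write $\cl{A}=\cl{A}_B$ and $\cl{A}'=\cl{A}_{B'}$, and regard $y_i$ as an object of $\cl{A}'$. Each $r\in R_i$ gives an active map $y_i\to a_r$, where $a_r\in\cl{A}$ is its pasting diagram. From the list of reasons we read off two facts.
\begin{enumerate}
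\item[(a)] An active map out of an object of $\cl{A}$ lies in $\cl{A}$, and $\cl{A}$ is full in $\cl{A}'$.
\item[(b)] A map out of $y_i$ is either inert, or is uniquely of the form $y_i\to a_r\to a$ with $r\in R_i$. These cases are exclusive.
\end{enumerate}

Let $\cl{B}\subset\cl{A}'$ be the full subcategory on $\cl{A}$ and the $y_i$. We first show that $NB'$ can be computed on $\cl{B}$. For $X\in\Cw$ we have $\Map(NB',X)=\lim F^*X$, so it suffices to show that $F^*X$ is right Kan extended from $\cl{B}$. Let $a=(\theta,x)\in\cl{A}'$. By (a) and (b), active maps out of $\cl{B}$ stay in $\cl{B}$. Hence the inert subobjects of $a$ lying in $\cl{B}$ form a reflective subcategory of $\cl{B}\downarrow a$. This subcategory contains all the discs in $\theta$, and by the Segal condition $F^*X$ is right Kan extended from them. The limit is therefore $X(\theta)$, as required.

Let $j\colon\cl{A}\to\cl{B}$ be the inclusion. By (b), for a presheaf $Z$ on $\cl{A}$ we have
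\[ j_!Z(y_i)=\coprod_{r\in R_i}Z(a_r). \]
Thus $j_!1$ has value $R_i$ at $y_i$ and is a point elsewhere. Let $h_i$ be the presheaf on $\cl{B}$ represented by $y_i$. By the same formula, $\partial h_i=j_!j^*h_i$ is the subpresheaf of $h_i$ obtained by deleting the identity.

Let $U_i$ be the result of gluing copies of $h_i$, indexed by $R_i$, along $\partial h_i$. There is a unique map $\partial h_i\to j_!1$, and the elements of $j_!1(y_i)=R_i$ extend it to $U_i$. We obtain a square of presheaves
\[ \xymatrix{ \coprod_iU_i\ar[r]\ar[d] & \coprod_ih_i\ar[d]\\ j_!1\ar[r] & 1. } \]
At an object of $\cl{A}$ both horizontal maps are bijections. At $y_i$ the lower map is $R_i\to*$, and the upper map is the coproduct of $R_i\to*$ with a bijection. So the square is a pushout of presheaves of spaces.

Now apply $LF_!$. This takes the lower row to $NB\to NB'$ and takes $h_i$ to $D_{k_i}$. It takes $\partial h_i$ to the colimit of $F$ over $\cl{A}\downarrow y_i$. That colimit is $\partial D_{k_i}$, because the proper subdiscs of $y_i$ form a reflective subcategory. This gives the pushout, and all the constructions are natural.

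The attaching map restricts to $\bar e_i$ on $\partial D_{k_i}$. If $r$ is the trivial problem on $w$, then $y_i\to a_r=(D_{k_i},w)$ lies over an identity of $\Theta$ and is the identity on the boundary discs. So the corresponding copy of $D_{k_i}$ is mapped by $\bar w$.
\end{proof}

\subsection{Lifting diagrams}

\begin{proposition}\label{resolve}
Let $J$ be a small category, let $B\colon J\to\Mult$ and $X\colon J\to\Cw$ be diagrams, and let $\psi\colon NB\to X$ be a natural map. Then there is a diagram $C\colon J\to\LL$ and a map $B\to C$ such that $\psi$ extends to an equivalence $NC\to X$.
\end{proposition}

\begin{proof}
We use a small object argument. A \demph{task} $t$ at an object $j$ of $J$ is one of the following, each with an attaching datum in $B(j)$.
\begin{enumerate}
\item[(0)] A frame $e$ and a component of $X(j)[\psi\bar e]$. The datum is $(e,\emptyset)$.
\item[(1)] A problem. The datum consists of this problem alone, with its frame.
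\item[(2)] Two cells $w,w'$ of positive dimension with the same frame $e$, such that $\psi\bar w$ and $\psi\bar w'$ lie in the same component of $X(j)[\psi\bar e]$. The datum consists of $e$ and their two trivial problems.
\end{enumerate}
Write $j_t$ for the object at which $t$ lives, and $E_t$ for the extension of $B(j_t)$ by its single datum. By Lemma~\ref{pushout} we can extend $\psi_{j_t}$ over $NE_t$. In case (0) we send the new cell to the given component, in case (1) the extension is unique, and in case (2) we choose a path from $\psi\bar w$ to $\psi\bar w'$.

Let $B^+(j)$ be the extension of $B(j)$ with one cell for each task $t$ and each arrow $j_t\to j$, the datum being transported along that arrow. This is functorial in $j$, and we have a commutative square of diagrams in $\Mult$
\[ \xymatrix{ \coprod_tJ(j_t,-)\cdot B(j_t)\ar[r]\ar[d] & \coprod_tJ(j_t,-)\cdot E_t\ar[d]\\ B\ar[r] & B^+ } \]
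where the dot denotes a coproduct of copies. At each $j$, the lower row adjoins the images of the data adjoined by the upper row. By Lemma~\ref{pushout} and the pasting law, $N$ takes the square to a pushout. Since $N$ preserves coproducts and $J(j_t,-)\cdot(-)$ is left adjoint to evaluation at $j_t$, our chosen extensions determine a natural extension $NB^+\to X$ of $\psi$.

Repeat this construction countably many times and let $C$ be the union. As $N$ preserves filtered colimits, we obtain a map $\psi\colon NC\to X$. Every task for $C$ appears at a finite stage.

The tasks (1) ensure that $C(j)\in\LL$. Let $e$ be a frame of $C(j)$ and consider
\[ NC(j)[\bar e]\lra X(j)[\psi\bar e]. \]
The tasks (0) make this map surjective on components. By Theorem~\ref{cells} every component of its source is represented by a cell of $C(j)$, so in positive dimensions the tasks (2) make it injective on components. By Remark~\ref{frames} and Lemma~\ref{whitehead}(2), $\psi$ is an equivalence.
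\end{proof}

\section{Comparison}\label{comp}

In this section we show that $N$ inverts exactly the equivalences and that it is a localisation. We then treat the finite-dimensional case.

\subsection{Invertible cells and equivalences}

\begin{proposition}\label{invertible}
A cell $u$ of $C\in\LL$ is invertible if and only if $\bar u$ is invertible in $NC$.
\end{proposition}

\begin{proof}
A $k$-reason $r$ is a morphism $(D_k,\cod r)\to\dom r$ in $\cl{A}_C$. It therefore identifies $\overline{\cod r}$ with the composite in $NC$ of the diagram $\dom r$. If the source and target of $r$ are identity reasons, the identification fixes the frame. So composites and identities in $C$ realise to composites and identities in $NC$. The composite of a $k$-pasting diagram whose $k$-cells are invertible is again invertible. Hence the cells $u$ with $\bar u$ invertible satisfy both closure conditions of Definition~\ref{inv}, and this proves one implication.

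For the converse, let $G_m$ be the largest globular subset of $C_0$ whose cells above dimension $m$ are invertible in $C$. By Definition~\ref{inv}(1), a reason with domain in $TG_m$ has codomain in $G_m$. These cells and reasons form a submulticategory $C^{(m)}$, which lies in $\LL$, and $C$ is the increasing union of the $C^{(m)}$. So $NC=\colim_mNC^{(m)}$. This colimit is computed pointwise, and invertibility is witnessed by finitely many cells and paths. Thus if $\bar u$ is invertible in $NC$, it is invertible in some $NC^{(m)}$.

Fix $m$. We show by downward induction on dimension that a cell $u$ of $C^{(m)}$ which is invertible in $NC^{(m)}$ is invertible in $C$. Above dimension $m$ this holds by definition. Otherwise, use Theorem~\ref{cells} for $C^{(m)}$ to represent an inverse of $\bar u$ by a cell $v$. Choose composites and identities in $C^{(m)}$, and use the theorem again to represent invertible cells from the two composites to the identities. These representatives are invertible in $C$ by induction, so Definition~\ref{inv}(2) applies to $u$.
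\end{proof}

\begin{proposition}\label{detect}
A map $f$ in $\LL$ is an equivalence if and only if $Nf$ is an equivalence.
\end{proposition}

\begin{proof}
Let $w,w'$ be cells with frame $e$ in some $C\in\LL$. By completeness, Theorem~\ref{cells} and Proposition~\ref{invertible}, the cells $\bar w$ and $\bar w'$ lie in the same component of $NC[\bar e]$ precisely when there is an invertible cell $w\to w'$. Using Theorem~\ref{cells} and Remark~\ref{frames}, we see that condition (1) of Definition~\ref{equiv} says that $Nf$ is surjective. Condition (2) says that $Nf$ reflects invertibility. Now apply Lemma~\ref{whitehead}(1).
\end{proof}

By Lemma~\ref{whitehead}(3), condition (2) of Definition~\ref{equiv} can be omitted when all cells of the source are invertible above some dimension. This is the case in $\LL_n$.

\subsection{The localisation}

We use the following theorem of Mazel-Gee \cite{mg}. Let $\cl{C}$ be an $\infty$-category with a subcategory $W$ containing the equivalences. Write $\Fun([m],\cl{C})^W$ for the $\infty$-category of diagrams $[m]\to\cl{C}$ and transformations with components in $W$. As $m$ varies, the classifying spaces of these $\infty$-categories form a simplicial space, and the complete Segal space it generates is that of $\cl{C}[W^{-1}]$. The way we apply this follows the localisation criterion of Hinich \cite{hinich}.

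\begin{proposition}\label{loc}
Let $\cl{V}$ be a full subcategory of $\Cw$ closed under equivalence, and let $\cl{C}\subset\LL$ be the full subcategory of those $C$ with $NC\in\cl{V}$. Then $N$ induces an equivalence $\cl{C}[W^{-1}]\simeq\cl{V}$.
\end{proposition}

\begin{proof}
By the theorem just quoted, it suffices to show that each functor
\[ \Fun([m],\cl{C})^W\lra\Map([m],\cl{V}) \]
is a weak homotopy equivalence. The target is a space, so it suffices to show that the fibre $\cl{R}$ over each $X\colon[m]\to\cl{V}$ is weakly contractible. By Proposition~\ref{detect}, $\cl{R}$ is the full subcategory of the comma category $\Fun([m],\LL)\downarrow X$ on the pairs $(C,NC\to X)$ whose second component is an equivalence.

Proposition~\ref{resolve}, with $B$ empty, provides an object $C^0$ of $\cl{R}$. Now let $K$ be a finite poset. A functor $K\to\cl{R}$ is a diagram $C\colon K\times[m]\to\LL$ with an equivalence $NC\to X$, where $X$ is regarded as constant in $K$. Apply Proposition~\ref{resolve} to
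\[ N(C\amalg C^0)\simeq NC\amalg NC^0\lra X. \]
We obtain a functor $C'\colon K\to\cl{R}$ and natural transformations $C\to C'\leftarrow C^0$. Since $C^0$ is constant in $K$, our functor is null-homotopic.

Every map from a sphere to the classifying space of $\cl{R}$ is represented on some iterated barycentric subdivision of the boundary of a simplex, and such a subdivision is the nerve of a finite poset. So $\cl{R}$ is weakly contractible.
\end{proof}

\subsection{Finite dimensions}

Let $\cl{C}_n\subset\LL$ be the full subcategory of those $C$ with $NC\in\Cat_{(n,n)}$. Its objects may have many redundant cells above dimension $n$, and we now remove them.

\begin{proposition}\label{trunc}
We have $\LL_n\subset\cl{C}_n$, and the inclusion induces an equivalence $\LL_n[W^{-1}]\simeq\cl{C}_n[W^{-1}]$.
\end{proposition}

\begin{proof}
Let $C\in\LL_n$. Every cell above dimension $n$ is an identity, so $NC\in\Cat_{(\infty,n)}$ by Remark~\ref{frames} and Proposition~\ref{invertible}. Let $e$ be an $n$-frame of $NC$. By completeness, each iterated loop space of $NC[e]$ has the form $NC[e']$ for a $k$-frame $e'$ with $k>n$. By Theorem~\ref{cells} such a space has at most one component. So $NC[e]$ is discrete, and $C\in\cl{C}_n$.

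Conversely, let $C\in\cl{C}_n$. Theorem~\ref{cells} gives two facts.
\begin{enumerate}
\item[(a)] For $n$-cells $w,w'$ with frame $e$, there is a cell $w\to w'$ precisely when $\bar w$ and $\bar w'$ lie in the same component of $NC[\bar e]$. This is therefore an equivalence relation.
\item[(b)] For parallel $k$-cells $w,w'$ with $k>n$, there is always a cell $w\to w'$.
\end{enumerate}

We construct $tC\in\LL_n$ using the $n$-globular description that follows Definition~\ref{ndim}. Below dimension $n$ it agrees with $C$, and its $n$-cells are the equivalence classes in (a). For $n=0$ this completes the definition. For $n\geq1$ its $n$-reasons are defined to be its $n$-problems.

To define the codomain of such a problem, choose representatives for the $n$-cells in its pasting diagram. Solve the resulting problem in $C$ by a reason $r$, and take the class of $\cod r$. Suppose that other choices give $r'$. Choose an $(n+1)$-cell from each first representative to the second. These form a pasting diagram $\pi$ from $\dom r$ to $\dom r'$, and the codomain of a solution of $(\pi,r,r')$ is a cell $\cod r\to\cod r'$. So the class is well defined.

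An $n$-reason of $tC$ is determined by its domain, source and target. So identities and composition are forced, and the associativity and unit laws follow from those below dimension $n$. It remains to check that identities and composites have the correct codomains. For identities, use an identity reason of $C$. For a composite $r\circ\rho$, first lift the $n$-reasons in $\rho$ to $C$. Use their codomains as the representatives when lifting $r$, and compose the lifts in $C$. The result lifts $r\circ\rho$ and has the same codomain as the lift of $r$.

This defines a functor $t\colon\cl{C}_n\to\LL_n$. The quotient map in dimensions at most $n$ extends uniquely to a natural map $C\to tC$, which sends each higher cell to the formal identity on the class of its $n$-dimensional source. By (a) and (b), for each frame $e$ of $C$, every cell of $tC$ whose frame is the image of $e$ lifts to a cell with frame $e$. So $NC\to NtC$ is surjective, by Theorem~\ref{cells} and Remark~\ref{frames}. It is then an equivalence by Lemma~\ref{whitehead}(3).

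Thus $C\to tC$ is a natural map in $W$. It follows that $t$ preserves equivalences and is inverse to the inclusion after localisation.
\end{proof}

Collecting these results gives the comparison.

\begin{theorem}\label{main}
Realisation induces an equivalence of $\infty$-categories
\[ \LL[W^{-1}]\simeq\Cw, \]
and for every $n\geq0$ it induces equivalences
\[ \LL_{(\infty,n)}[W^{-1}]\simeq\Cat_{(\infty,n)}\qquad\text{and}\qquad\LL_n[W^{-1}]\simeq\Cat_{(n,n)}. \]
In each case the maps that become invertible are exactly the equivalences of Definition~\ref{equiv}.
\end{theorem}

\begin{proof}
The first equivalence is Proposition~\ref{loc} with $\cl{V}=\Cw$. By Remark~\ref{frames} and Proposition~\ref{invertible}, we have $C\in\LL_{(\infty,n)}$ if and only if $NC\in\Cat_{(\infty,n)}$. So Proposition~\ref{loc} also gives the second equivalence. For the third, combine it with Proposition~\ref{trunc}. The last statement is Proposition~\ref{detect}.
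\end{proof}

\begin{remark}
Taking $n=0$ in the second equivalence gives the homotopy hypothesis for Definition $\LL$: the contractible globular multicategories in which every cell of positive dimension is invertible have the homotopy theory of spaces.
\end{remark}

\end{document}
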